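\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\G}{\mathsf G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}

\title{The $Z$-invariant Andrews--Baxter--Forrester models\\ via corner transfer matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Andrews--Baxter--Forrester models are $Z$-invariant height models indexed by an integer $r\ge4$. The first one is the $Z$-invariant Ising model; the others have no known dimer representation. We solve all of them throughout the ordered regime (regime III), on arbitrary isoradial graphs. We construct $2(r-2)$ Gibbs measures whose probabilities have a \emph{local} expression, and we prove that Baxter's corner transfer matrix exists and has the predicted spectrum. This establishes the 1984 formula of Andrews, Baxter and Forrester for the local height probabilities, and the exponents $(j^2-1)/(8(r-1))$ attached to the unitary minimal models of conformal field theory. We also prove a local formula for the free energy and find its singularity at the critical point.
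\end{abstract}

\section{Introduction}

Baxter's $Z$-invariant models \cite{Bax78} live on an \emph{isoradial} graph $\G$. The vertices of $\G$ and of its dual then form a rhombus tiling $\G^\diamond$ of the plane. The weights depend on the rhombus angles and on an elliptic parameter playing the role of temperature, and they satisfy the Yang--Baxter equation. Probabilities in such a model are expected to be \emph{local}: the probability of an event should not depend on the graph away from that event.

For free fermions this is well understood. After Kenyon's work on critical dimers \cite{Ken}, Boutillier, de Tili\`ere and Raschel \cite{BTR} found local formulas for a Gibbs measure and for the free energy of the $Z$-invariant Ising model at every temperature; see also \cite{CIM} for spin correlations and \cite{BCT} for dimers in higher genus. The authors of \cite{BTR} conclude that locality is due to $Z$-invariance rather than to criticality. They also point out that $Z$-invariance comes with no method for finding local expressions. Their own method is to invert a Kasteleyn operator, and it is limited to free fermions.

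In this paper we derive local expressions from the Yang--Baxter equation itself, for the hierarchy of Andrews, Baxter and Forrester \cite{ABF}. Fix an integer $r\ge4$ and $t\in(0,1)$, and let
\[
\vt(v)=\sum_{n\ge0}(-1)^nt^{n(n+1)/2}\sin\frac{(2n+1)\pi v}{r}.
\]
A \emph{height function} maps the vertices of $\G^\diamond$ to $\{1,\dots,r-1\}$ and changes by $\pm1$ along each edge. A rhombus with heights $a,c$ at its two corners of angle $\pi v$, and $b,d$ at the other two, has the positive weight
\begin{equation}\label{eq:W}
W^{ac}_{bd}(v)=\Bigl(\frac{\vt(a)\vt(c)}{\vt(b)\vt(d)}\Bigr)^{v/2}\times
\begin{cases}
\vt(1-v)/\vt(1)&\text{if }a\ne c,\\
\vt(a\pm v)/\vt(a)&\text{if }a=c,\ b=d=a\pm1,\\
\sqrt{\vt(b)\vt(d)}\,\vt(v)/(\vt(a)\vt(1))&\text{if }a=c,\ b\ne d.
\end{cases}
\end{equation}
This is regime III of \cite{ABF}. The critical point is $t=0$. As $t\to1$ there are $2(r-2)$ ground states, in which the heights alternate between $m$ and $m+1$. For $r=4$ one recovers the model of \cite{BTR} with $k^2\in(0,1)$.

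Orient the edges of $\G^\diamond$ upwards, and give the \emph{parameter} $1-\theta/\pi$ to an edge of direction $\theta\in(0,\pi)$. A \emph{lens} is the region between two non-crossing upward paths with the same endpoints. The normalization $\kappa$ below is the explicit function \eqref{eq:kappa}. Our first result is a local expression for Gibbs measures.

\begin{thm}\label{thm:local}
Let $1\le m\le r-2$. There are Hilbert spaces $\cH_1,\dots,\cH_{r-1}$, a positive Hilbert--Schmidt operator $A=\bigoplus A_a$ on $\bigoplus\cH_a$, and contractions $\Phi_{ba}(v):\cH_a\to\cH_b$, depending only on $(r,t,m)$, with the following property.

For every isoradial graph $\G$, and each choice of the parity of the heights on $\G$, there is a Gibbs measure $\PP_m$ under which a configuration $h$ of that parity on a lens has probability
\begin{equation}\label{eq:local}
\PP_m(h)=\prod_{\mathrm{rhombi}}\frac{W}{\kappa}\;\cdot\;
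\Tr\Bigl(A\,\Phi_{q_nq_{n-1}}(w_n)\cdots\Phi_{q_1q_0}(w_1)\,A\,\Phi_{p_0p_1}(v_1)\cdots\Phi_{p_{n-1}p_n}(v_n)\Bigr).
\end{equation}
Here $p_i,v_i$ are the heights and parameters along the left boundary, from bottom to top, and $q_i,w_i$ are those along the right boundary. More generally, the joint law of the heights at finitely many vertices depends only on the steps of paths joining these vertices.
\end{thm}

The operator $A$ is the corner transfer matrix of a half-plane. We compute its whole spectrum in Theorem~\ref{thm:spectrum}, and deduce our main result.

\begin{thm}\label{thm:lhp}
For every isoradial graph, every vertex $y$ of $\G^\diamond$ and every height $a$ of the parity allowed at $y$,
\[
\PP_m(h_y=a)=\frac{\vt(a)\chi_m(a)}{\sum_{a'\equiv a\,(2)}\vt(a')\chi_m(a')},
\qquad
\chi_m(a)=\sum_{k\ge1}t^{\frac{k^2}{8(r-1)}}\sin\frac{\pi km}{r-1}\,\sin\frac{\pi ka}{r}.
\]
\end{thm}

The critical exponents follow. Consider the order parameters $o_j(a)=\sin(\pi ja/r)/\vt(a)$, which at $t=0$ are those of Pasquier \cite{Pas}.

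\begin{cor}\label{cor:exp}
Let $y,y'$ be neighbors in $\G^\diamond$ and $2\le j\le r-2$. As $t\to0$,
\[
\tfrac12\,\EE_m\bigl[o_j(h_y)+o_j(h_{y'})\bigr]
=t^{\frac{j^2-1}{8(r-1)}}\left(\frac{\sin\frac{\pi jm}{r-1}}{\sin\frac{\pi m}{r-1}}+o(1)\right).
\]
\end{cor}

For $r=4$ this is the Onsager--Yang exponent $1/8$. For $r=5$ it gives the exponents $3/32$ and $1/4$ of the tricritical Ising class.

Suppose next that $\G$ is $\Z^2$-periodic. Let $\mathsf E_1$ be the edge set of $\G/\Z^2$ and $\bar\theta_e$ the rhombus half-angle of the edge $e$. The free energy is $F=-\lim n^{-2}\log Z(\G/n\Z^2)$.

\begin{thm}\label{thm:free}
One has $F=-\sum_{e\in\mathsf E_1}\log\kappa(2\bar\theta_e/\pi)$. If $r$ is odd, $F$ extends analytically to $t=0$. If $r$ is even, $F$ is the sum of a function analytic at $t=0$ and of
\[
\frac4\pi\Bigl(\sum_{e\in\mathsf E_1}\sin2\bar\theta_e\Bigr)\,t^{r/2}\log t\,\bigl(1+O(t)\bigr).
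\]
\end{thm}

\begin{rem}\
\begin{itemize}
\item On the square lattice, the formulas of Theorems~\ref{thm:lhp} and~\ref{thm:free} were found in \cite{ABF}. Huse \cite{Huse} matched the exponents with the unitary minimal models, and $\chi_m(a)$ is a Virasoro character up to normalization \cite{DJMO}. The derivation in \cite{ABF} uses Baxter's corner transfer matrix method \cite[Chapter 13]{Bax82}. That method assumes that the infinite matrices exist, are analytic and periodic in $v$, and have a discrete spectrum that can be followed to zero temperature. To our knowledge Theorem~\ref{thm:lhp} had not been proved for any $r\ge5$, even on the square lattice. From \cite{ABF} we use only the local identities \eqref{eq:YB} and the combinatorial identity \eqref{eq:sum}.
\item Traces of the form \eqref{eq:local} were proposed in the vertex operator approach \cite{JMO,FJMMN,LP}, where their identification with lattice probabilities is a hypothesis. Here the operators are constructed from the lattice model.
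\item Rigorous exact results beyond free fermions exist for the six-vertex and random-cluster models, see \cite{DKKMT,FK}. These models have trigonometric weights.
\item On a lattice of congruent rhombi our $2(r-2)$ measures are distinct and ergodic, and they describe the limit of wide cylinders (Proposition~\ref{prop:pure}). We do not prove that there are no other Gibbs measures, and we do not treat the other regimes of \cite{ABF}.
\end{itemize}
\end{rem}

The proof starts from the following observation. A row of normalized weights is unitary when $\re v=0$ and, read in the opposite direction, when $\re v=1$. The maximum principle then bounds it in between, uniformly in its length. Applied to a fused row, this controls the error in the inversion relation, which is assumed small in \cite{Str,KZ,BR}, and yields a spectral gap for every $t\in(0,1)$.

We then \emph{define} $A^2$ as the reduced density matrix of a half-line, as suggested by \cite{PKL}. The spectral flow of \cite{HW,BMNS} shows that it exists and varies continuously with $t$. A Liouville argument, borrowed from Borchers' work in quantum field theory \cite{Bor}, shows that conjugation by $A^v$ shifts the spectral parameter, as predicted in \cite{Tha}. Baxter's periodicity argument can then be carried out.

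\paragraph{Outline of the paper.}
\begin{itemize}
\item \textbf{Section~\ref{sec:model}.} Height functions, properties of the weights, the Ising case.
\item \textbf{Section~\ref{sec:cyl}.} Transfer matrices on a cylinder: inversion relation and spectral gap.
\item \textbf{Section~\ref{sec:ctm}.} Construction of $A$ and $\Phi$, commutation relations, spectrum of $A$.
\item \textbf{Section~\ref{sec:gibbs}.} Gibbs measures on isoradial graphs: proofs of Theorems~\ref{thm:local} and~\ref{thm:lhp}.
\item \textbf{Section~\ref{sec:phase}.} Free energy and phase transition: proofs of Theorem~\ref{thm:free} and Corollary~\ref{cor:exp}.
\end{itemize}

\section{The models}\label{sec:model}

\subsection{Isoradial graphs and height functions}

As in \cite{BTR}, rhombus angles are bounded away from $0$ and $\pi$. We choose coordinates so that no edge of $\G^\diamond$ is horizontal or vertical. A \emph{train-track} is a maximal chain of rhombi glued along parallel edges; it inherits the parameter of these edges.

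A lens can be \emph{swept}: one passes from its left boundary to its right boundary through upward paths, crossing one rhombus at a time \cite{Eln}. Each step exchanges two consecutive edges with parameters $v_i<v_{i+1}$, and the rhombus crossed has angle $\pi(v_{i+1}-v_i)$ at its bottom and top corners. We also use a lemma of de Tili\`ere \cite{dT}: a finite simply connected union of rhombi of $\G^\diamond$ can be completed, with no new edge direction, into a rhombus tiling of a convex polygon. Such a polygon is a lens.

Height functions have the following \emph{extension property}. Heights prescribed on a set of vertices, with consistent parity and $1$-Lipschitz for the graph distance, extend to a height function. Indeed, take $z\mapsto\min_y(h_y+\operatorname{dist}(y,z))$, and then its minimum with the height function of the same parity with values in $\{r-2,r-1\}$. In particular, two height functions of the same parity can be glued across a layer of width $r$.

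\subsection{The weights}

Define $\eps$, $x$ and $\tau$ by $t=e^{-2\pi^2/(r\eps)}$, $x=e^{-\eps}$ and $\tau=2\pi/\eps$, so that $x\to0$ is the zero temperature limit. Set
\[
\Theta(z)=\prod_{n\ge0}(1-x^{2rn}z)(1-x^{2r(n+1)}/z),\qquad s_a=\Theta(x^{2a}).
\]
By Poisson summation and the triple product identity, up to factors independent of $v$,
\begin{equation}\label{eq:theta}
\vt(v)\ \propto\ \sum_{n\in\Z}(-1)^nx^{(v+rn-r/2)^2/r}\ \propto\ x^{v^2/r-v}\,\Theta(x^{2v}).
\end{equation}

A \emph{path} is a sequence of heights $(p_j)$ with $|p_{j+1}-p_j|=1$. Paths of a given length form an orthonormal basis of a Hilbert space. The operator $W_j(v)$ changes $p_j=b$ into $d$ with coefficient $W^{p_{j-1}p_{j+1}}_{bd}(v)$. The Yang--Baxter and inversion relations \cite{ABF} read
\begin{equation}\label{eq:YB}
\begin{gathered}
W_j(u)W_{j+1}(u+v)W_j(v)=W_{j+1}(v)W_j(u+v)W_{j+1}(u),\\
W_j(v)W_j(-v)=\vt(1+v)\vt(1-v)/\vt(1)^2.
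\end{gathered}
\end{equation}
The prefactor in \eqref{eq:W} is a gauge factor which cancels from both relations. Directly from \eqref{eq:W}, the weights are symmetric in $(a,c)$ and in $(b,d)$, and
\begin{equation}\label{eq:cross}
W^{ac}_{bd}(v)=W^{bd}_{ac}(1-v),\qquad W^{ac}_{bd}(0)=\delta_{bd},\qquad W_j(v)^*=W_j(\bar v).
\end{equation}

For $-1<\re v<2$ define
\begin{equation}\label{eq:kappa}
\log\kappa(v)=\eps\sum_{n\in\Z}K_v(n\eps),\qquad
K_v(u)=\frac{\cosh((r-2)u)\sinh(vu)\sinh((1-v)u)}{u\sinh(ru)\cosh u}.
\end{equation}
Then $\kappa(0)=1$ and $\kappa(1-v)=\kappa(v)$. Moreover $\kappa(v)\kappa(-v)=\vt(1+v)\vt(1-v)/\vt(1)^2$, since by \eqref{eq:theta} both sides have logarithm
\[
-\frac{2\eps v^2}{r}-2\sum_{n\ge1}\frac{\cosh((r-2)n\eps)}{n\sinh(rn\eps)}\bigl(\cosh(2n\eps v)-1\bigr).
\]
The \emph{normalized weights} $R=W/\kappa$ therefore satisfy the Yang--Baxter equation, \eqref{eq:cross}, and $R_j(v)R_j(-v)=1$. In particular $R_j(v)$ is unitary for imaginary $v$.

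Let $\zeta=x^v$, and let $\kappa_0$ be defined like $\kappa$ without the term $n=0$. Then \eqref{eq:theta} gives
\begin{equation}\label{eq:B}
R^{ac}_{bd}(v)=\Bigl(\frac{s_as_c}{s_bs_d}\Bigr)^{v/2}B^{ac}_{bd}(\zeta),
\end{equation}
where, in the three cases of \eqref{eq:W}, $\kappa_0B$ equals
\[
\frac{\zeta\,\Theta(x^2\zeta^{-2})}{s_1},\qquad
\frac{\Theta(x^{2a}\zeta^{\pm2})}{s_a},\qquad
\frac{x\,\Theta(\zeta^2)\sqrt{s_bs_d}}{\zeta\,s_as_1}.
\]
Thus $B$ is a single-valued function of $\zeta$, that is, it has period $i\tau$ in $v$. It is analytic in $x$ down to $x=0$, where
\begin{equation}\label{eq:x0}
B^{ac}_{bd}(\zeta)=\zeta^{|a-c|/2}\,\delta_{bd}.
\end{equation}

We also need $\Gamma_j=W_j(-1)$. For fixed $a,c$, the matrix $x^{-2/r}W^{ac}_{bd}(-1)$ equals
\begin{equation}\label{eq:Gamma}
\frac{s_2s_b}{x\,s_1\sqrt{s_as_c}}\quad\text{if }a\ne c,\qquad
\frac{s_{a-1}s_{a+1}}{s_a^2}\,(2\delta_{bd}-1)\quad\text{if }a=c,
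\end{equation}
where $s_0=s_r=0$. So $\Gamma_j\ge0$. Its kernel is the range of $W_j(1)$: it is trivial if $a\neq c$, and spanned by the vector $\iota$ with all entries equal to $1$ if $a=c$.

\subsection{The Ising case}

For $r=4$, put the height $2$ on dual vertices and view the heights $1,3$ as spins on $\G$. The coupling of an edge is given by $e^{2J}=\vt(2-v)/\vt(v)$ with $v=1-2\bar\theta_e/\pi$. If $t=e^{-\pi K'/K}$ is the nome of the modulus $k$, this equals $(1+\operatorname{sn}\theta)/\operatorname{cn}\theta$ with $\theta=(1-v)K$: the two functions have the same zeros, poles and multipliers, and agree at $v=1$. These are the couplings of \cite{BTR}.

\section{Transfer matrices on the cylinder}\label{sec:cyl}

From now on we fix $x_1<1$ and assume $x\le x_1$. Positive constants $C,\alpha$ depend only on $r$ and $x_1$. \emph{The strip} is $\{0\le\re v\le1\}$, and its \emph{middle half} is $\{\frac14\le\re v\le\frac34\}$.

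For $w$ in the middle half, let $g_w$ be the sum of the Green functions of the strip with poles at the points of $w+i\tau\Z$. Then
\begin{equation}\label{eq:green}
g_w\ge\alpha\eps\ \text{ on the middle half},\qquad \partial_{\re v}\,g_w(0)\ge\alpha\eps .
\end{equation}
Indeed, with $\eps_1=-\log x_1$, at least $\eps/\eps_1$ poles lie within vertical distance $2\pi/\eps_1$ of any given point, and each contributes at least a constant.

\subsection{Single and double rows}

Let $p=(p_0,\dots,p_n)$ and $q=(q_0,\dots,q_n)$ be paths. The row of $n$ faces with bottom $p$ and top $q$ has weight
\[
R_v(q,p)=\prod_{j=1}^nR^{q_{j-1}p_j}_{q_jp_{j-1}}(v),
\]
which is zero unless $|q_j-p_j|=1$ for all $j$. By \eqref{eq:cross}, exchanging $p$ and $q$ replaces $v$ by $1-v$, and so does reversing both paths. A \emph{block} of a row is the matrix obtained by fixing the heights at its two ends.

\begin{lem}\label{lem:row}
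For $v$ in the strip and every $n$, the blocks of $R_v$ have norm at most $1$.
\end{lem}

\begin{proof}
The number $R_v(q,p)$ is the coefficient of $R_n(v)\cdots R_1(v)$ from $(q_0,p_0,\dots,p_n)$ to $(q_0,\dots,q_n,p_n)$. So for $\re v=0$ a block is a submatrix of a unitary matrix, and for $\re v=1$ it is the transpose of such a submatrix. Blocks are bounded in the strip by \eqref{eq:B}, and the three lines theorem applies.
\end{proof}

Now stack a row of parameter $v$ on a row of parameter $v+1$. Put
\[
Y_j=R_j(v)R_{j+1}(v+1),\quad Y'_j=R_j(v+1)R_{j+1}(v),\quad M=Y_n\cdots Y_1,\quad M'=Y'_n\cdots Y'_1 .
\]
The coefficient of $M$ from $(q_0,k_0,p_0,\dots,p_n)$ to $(q_0,\dots,q_n,k_n,p_n)$ is
\[
\sum_{k_1,\dots,k_{n-1}}R_v(q,k)\,R_{v+1}(k,p),
\]
and $M'$ is the same with the two parameters exchanged. We call $k_0$ and $k_n$ the auxiliary indices. By \eqref{eq:cross} and inversion, if $q_0=p_0$ then
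\begin{equation}\label{eq:singlet}
\sum_{k_0}R^{q_0k_1}_{q_1k_0}(v)\,R^{k_0p_1}_{k_1p_0}(v+1)=\delta_{q_1p_1}.
\end{equation}
In words, the auxiliary vector $\iota$ propagates to the right and forces $q=p$. The complementary part decays exponentially. Let $Q_j$ be the orthogonal projection on the range of $\Gamma_j$.

\begin{lem}\label{lem:double}
For $|\re v|\le\frac14$, the blocks of $Q_{n+1}M$ have norm at most $Cx^{\alpha n-1}$.
\end{lem}

\begin{proof}
The Yang--Baxter equation gives $\Gamma_{j+1}Y_j=Y_j'\Gamma_j$. Set $N(v)=\Gamma_{n+1}M=M'\Gamma_1$.

If $\re v=-\frac12$, then $Y_j^*=R_{j+1}(-v)R_j(-v-1)=(Y'_j)^{-1}$. Hence $M^*\Gamma_{n+1}M=\Gamma_1$, and $\|N(v)\|\le\|\Gamma\|$ because $\Gamma\ge0$. Reversing the paths turns $M'$ at $v$ into $M$ at $-v$ and exchanges the auxiliary indices. Up to a permutation of the basis, the blocks of $N(v)$ are thus blocks of $N(-v)$. So they are bounded by $\|\Gamma\|$ on both lines $\re v=\pm\frac12$.

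Next, $Q_{j+1}Y_j=Q_{j+1}Y_jQ_j$, so that $Q_{n+1}M=(Q_{n+1}Y_n)\cdots(Q_2Y_1)$. At $v=0$ we have $Y_j=W_{j+1}(1)$ and every factor vanishes. Therefore $N$ has a zero of order at least $n$ at $0$. In a block, the $v$-dependent prefactors of \eqref{eq:B} multiply to $(s_{q_0}s_{p_n}/s_{q_n}s_{p_0})^{v/2}$, so there is such a zero at every point of $i\tau\Z$.

By the maximum principle and \eqref{eq:green}, shifted by $\frac12$, the blocks of $N$ have norm at most $\|\Gamma\|x^{\alpha n}$ for $|\re v|\le\frac14$. Finally, by \eqref{eq:Gamma} the nonzero eigenvalues of $\Gamma$ are within a factor $C/x$ of each other.
\end{proof}

\subsection{The inversion relation}

For even $L$, the transfer matrix $T_L(v)$ has coefficients $R_v(q,p)$, indexed by closed paths of length $L$. By the Yang--Baxter equation these matrices commute. They satisfy $T_L(v)^*=T_L(1-\bar v)$, so they are normal. The matrix $T_L(0)$ is the shift $q_j=p_{j-1}$. The prefactors of \eqref{eq:B} cancel, so $T_L$ is a function of $\zeta$.

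A \emph{local operator} supported in $[i,j]$ is a linear combination of \emph{matrix units} $|p\ra\la p'|$, where $p,p'$ are paths on $[i,j]$ that agree at $i$ and at $j$.

\begin{prop}\label{prop:inv}\
\begin{enumerate}
\item[(a)] For $|\re v|\le\frac14$, $\|T_L(v)T_L(v+1)-1\|\le Cx^{\alpha L-1}$.
\item[(b)] Let $X$ be supported in $[0,\ell]$, let $\re v=0$ and $\ell<n<L$. There is an operator $\beta_v^n(X)$, supported in $[0,n]$ and independent of $L$, such that
\[
\|T_L(v)XT_L(v)^*-\beta^n_v(X)\|\le C_X\,x^{\alpha(n-\ell)-1}.
\]
\end{enumerate}
\end{prop}

\begin{proof}
In (a) the product is the trace of $M$ over the auxiliary index. Insert $(1-Q)+Q$. The first term is the identity by \eqref{eq:singlet}, and the second is bounded by Lemma~\ref{lem:double}.

In (b) we have $T_L(v)^*=T_L(v+1)$, so we get the same trace with $X$ placed between the two rows. Insert $(1-Q)+Q$ at position $n$. In the first term, $\iota$ propagates from $n$ to $L$ and forces $q=p$ on $[n,L]$. This term defines $\beta^n_v(X)$. The second term is a bounded number of tensor products of three blocks. The block on $[0,\ell]$ is bounded by $C_X$, the one on $[\ell,n]$ by Lemma~\ref{lem:double}, and the one on $[n,L]$ by Lemma~\ref{lem:row}.
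\end{proof}

\subsection{The spectral gap}

The associated Hamiltonian is the self-adjoint operator
\[
H_L=T_L^{-1}\partial_\zeta T_L\big|_{\zeta=1}=\sum_j\partial_\zeta B_j(1).
\]

\begin{prop}\label{prop:gap}
For $L$ large enough there is a subspace $\cG_L$ of dimension $2(r-2)$, invariant under all $T_L(v)$, with the following properties. All terms $o(1)$ are uniform in $x\le x_1$ and $v$ as $L\to\infty$.
\begin{enumerate}
\item[(a)] In the strip, $\|T_L(v)\|\le1+o(1)$, and $T_L(v)=T_L(0)+o(1)$ on $\cG_L$.
\item[(b)] In the middle half, $T_L(v)$ has norm at most $(1+o(1))x^\alpha$ on $\cG_L^\perp$.
\item[(c)] $H_L=o(1)$ on $\cG_L$, and $H_L\ge\alpha-o(1)$ on $\cG_L^\perp$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $\eta=x_1^{\alpha L-1}$. Let $\Lambda(v)$ be the eigenvalue of a common eigenvector. It has period $i\tau$, and
\[
\Lambda(1-\bar v)=\overline{\Lambda(v)},\qquad \Lambda(v)\Lambda(v+1)=1+O(\eta)\quad\text{for }|\re v|\le\tfrac14 .
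\]
So $|\Lambda|=1+O(\eta)$ on the boundary of the strip, and all zeros in the strip lie in its middle half. Hence
\[
\log|\Lambda|=u-\sum_wg_w,
\]
where $w$ runs over the zeros modulo $i\tau$, and $u$ is harmonic and $O(\eta)$. The function $u-\frac12\log|\Lambda(v)\Lambda(v+1)|$ is harmonic and $O(\eta)$ for $0<\re v<\frac14$, and vanishes on $\re v=0$. By reflection, $\nabla u=O(\eta)$ on $\re v=0$. By symmetry and the maximum principle, this holds in the whole strip.

Let $\cG_L$ be spanned by the eigenvectors for which $\Lambda$ has no zero in the strip. The eigenvalue of $H_L$ is $-\eps^{-1}\partial_{\re v}\log|\Lambda|$ at $0$. So (a), (b) and (c) follow from \eqref{eq:green}.

It remains to find the dimension. The winding numbers of $\Lambda$ on the circles $|\zeta|=1$ and $|\zeta|=x$ are opposite. Thus $\Lambda$ has no zero if and only if the first one vanishes, and $\cG_L$ is the kernel of
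\[
\frac1{2\pi i}\oint_{|\zeta|=1}T_L^{-1}\,dT_L .
\]
This normal matrix has integer eigenvalues and is continuous in $x\in[0,x_1]$, so its kernel has constant dimension. At $x=0$, by \eqref{eq:x0}, it is the multiplication by $\frac12\sum_j|p_{j+1}-p_{j-1}|$. Its kernel is then spanned by the $2(r-2)$ alternating paths.
\end{proof}

\section{Corner transfer matrix and vertex operators}\label{sec:ctm}

\subsection{The half-line spaces}

The gap allows us to transport the alternating paths from $x=0$ to any $x\le x_1$. This is an application of the spectral flow, postponed to Appendix~\ref{app}. The outcome is the following.

\begin{prop}\label{prop:flow}
The space $\cG_L$ has an orthonormal basis $(\Psi_L^{m,\pm})_{1\le m\le r-2}$ such that $T_L(0)\Psi_L^{m,\pm}=\Psi_L^{m,\mp}$. The coefficients of a local operator between distinct basis vectors tend to $0$ as $L\to\infty$. For each $m$ there are Hilbert spaces $\cH_a$ and isometries $V_{ba}:\cH_a\to\cH_b$, $|a-b|=1$, with the following properties.
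\begin{enumerate}
\item[(a)] $V_{ba}^*V_{ba'}=\delta_{aa'}$ and $\sum_aV_{ba}V_{ba}^*=1$. Write $V_p=V_{p_0p_1}\cdots V_{p_{n-1}p_n}$. The operators $V_pV_q^*$, with $p,q$ of equal length, act irreducibly on each of $\cH^\pm=\bigoplus_{(-1)^a=\pm1}\cH_a$.
\item[(b)] Let local operators act through the $V_p$ on $\cF^\pm=\bigoplus_{(-1)^a=\pm1}\cH_a\otimes\cH_a$, the two factors carrying $(p_0,p_{-1},\dots)$ and $(p_0,p_1,\dots)$. These actions are irreducible, and there are unit vectors $\Omega^\pm\in\cF^\pm$ with
\[
\la\Omega^\pm,X\Omega^\pm\ra=\lim_L\la\Psi_L^{m,\pm},X\Psi_L^{m,\pm}\ra .
\]
These two states are invariant under the reflection $j\mapsto-j$.
\item[(c)] Let $\Omega_a$ be the component of $\Omega=\Omega^++\Omega^-$ in $\cH_a\otimes\cH_a$. The ordered Schmidt coefficients of $\Omega_a$, and the numbers $\la\Omega,X\Omega\ra$, are continuous in $x\in[0,x_1]$. At $x=0$, the $\Omega^\pm$ are product vectors describing the two paths that alternate between $m$ and $m+1$.
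\end{enumerate}
\end{prop}

One should think of $\cH_a$ as a space of half-infinite paths starting at $a$, and of $V_{ba}$ as prepending the height $b$. We now fix $m$ and write
\[
\Psi_L=\Psi_L^{m,+}+\Psi_L^{m,-},\qquad \cF=\cF^+\oplus\cF^-,\qquad \omega(X)=\la\Omega,X\Omega\ra .
\]
The functional $\omega$ is invariant under translations and under the reflection. Take Schmidt decompositions $\Omega_a=\sum_i\lambda_i\,e_i'\otimes e_i$. The \emph{corner transfer matrix} is
\[
A_a=\sum_i\lambda_i|e_i\ra\la e_i|=\sum_i\lambda_i|e'_i\ra\la e'_i| .
\]
The two expressions agree by reflection invariance. The trace of $A^2$ on each of $\cH^\pm$ is $1$.

\subsection{The transfer matrix in infinite volume}

Let $\cM=\bigoplus_a1\otimes\mathcal B(\cH_a)$. It is the weak closure of the local operators supported in $[0,\infty)$.

\begin{lem}\label{lem:T}
The limits $\la X\Omega,T(v)X'\Omega\ra=\lim_L\la X\Psi_L,T_L(v)X'\Psi_L\ra$, for local $X,X'$, define contractions $T(v)$ of $\cF$. They are weakly continuous in the strip, holomorphic inside, and have period $i\tau$. They satisfy $T(v)\Omega^\pm=\Omega^\mp$ and $T(v)^*=T(1-\bar v)$. In the middle half, their norm on $\{\Omega^+,\Omega^-\}^\perp$ is at most $x^\alpha$. For $\re v=0$, $T(v)$ is unitary and $T(v)\cM T(v)^*\subset\cM$.
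\end{lem}

\begin{proof}
Let $\re v=0$. By Proposition~\ref{prop:inv}(b), $\beta_v^n(X')$ converges in norm to some $\beta_v(X')$, uniformly in $v$. By Propositions~\ref{prop:inv}(a) and~\ref{prop:gap}(a),
\[
T_L(v)X'\Psi_L=\beta_v^n(X')\Psi_L+O(x^{\alpha n})+o(1).
\]
So the limits exist uniformly on $\re v=0$. By reflection they exist uniformly on $\re v=1$, hence in the strip. Proposition~\ref{prop:gap}(a) shows that they define contractions exchanging $\Omega^\pm$.

On $\re v=0$ we have $T(v)X'\Omega=\beta_v(X')\Omega$. Since $T_L(v)$ is asymptotically unitary, $\beta_v$ is multiplicative and $T(v)$ is an isometry. So is its adjoint $T(v+1)$, by reflection. Thus $T(v)X'T(v)^*=\beta_v(X')$, which belongs to $\cM$ if $X'$ is supported in $[0,\infty)$.

If $X'\Omega\perp\Omega^\pm$, the projection of $X'\Psi_L$ on $\cG_L$ tends to $0$ by Proposition~\ref{prop:flow}. The bound $x^\alpha$ then follows from Proposition~\ref{prop:gap}(b).
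\end{proof}

Let $T_{ba}(v)$ be the component of $T(v)$ from $\cH_a\otimes\cH_a$ to $\cH_b\otimes\cH_b$. The unitary $T(0)$ implements the shift, and so does $\bigoplus V_{ab}^*\otimes V_{ba}$. By irreducibility,
\begin{equation}\label{eq:shift}
T_{ba}(0)\doteq V_{ab}^*\otimes V_{ba},\qquad T_{ba}(1)\doteq V_{ba}\otimes V_{ab}^*,
\end{equation}
where $\doteq$ denotes equality up to a constant phase.

\subsection{Vertex operators}

\begin{prop}\label{prop:vo}
The operator $A$ is injective. The \emph{vertex operators} $\Phi_{ba}(v)=A_b^vV_{ba}A_a^{-v}$ are contractions for $v$ in the strip, and
\begin{equation}\label{eq:TPhi}
T_{ba}(v)\doteq\Phi_{ba}(1-v)\otimes\Phi_{ba}(v).
\end{equation}
Moreover $\Phi_{ba}(1)=\gamma_{ba}V_{ab}^*$ with $|\gamma_{ba}|=1$.
\end{prop}

\begin{proof}
The closure of $\cM\Omega$ is invariant under $T(v)$ for $\re v=0$. By analytic continuation it is invariant under $T(1)=T(0)^{-1}$. It therefore contains $T(0)^{-n}\cM T(0)^n\Omega$ for all $n$, hence $X\Omega$ for all local $X$. So $\cM\Omega$ is dense, which means that $A$ is injective. Both $(e_i)$ and $(e'_i)$ are then orthonormal bases.

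Take Schmidt indices $i,k$ for $\Omega_a$ and $j,l$ for $\Omega_b$, and put
\[
f(v)=\la e_l'\otimes e_j,T(v)\,e_k'\otimes e_i\ra,\quad
\tilde f(v)=\la e_i'\otimes e_k,T(v)\,e_j'\otimes e_l\ra,\quad
\mu=\frac{\lambda_j\lambda_k}{\lambda_i\lambda_l}.
\]
The operator $X=1\otimes|e_i\ra\la e_k|$ belongs to $\cM$, and $X'=|e'_l\ra\la e_j'|\otimes1$ commutes with $\cM$. For $\re v=0$, Lemma~\ref{lem:T} shows that $X'^*$ commutes with $T(v)XT(v)^*$. Hence
\[
\la X'\Omega,T(v)X\Omega\ra=\la X^*\Omega,T(v)^*X'^*\Omega\ra,\qquad\text{that is,}\qquad \tilde f(v+1)=\mu f(v).
\]
Exchanging the roles of the indices gives $f(v+1)=\mu\tilde f(v)$. The functions $\mu^{-v}(f\pm\tilde f)$ thus extend, periodically or antiperiodically, to bounded entire functions. By Liouville's theorem $f(v)=\mu^vf(0)$. With \eqref{eq:shift} this says that, coefficient by coefficient,
\[
T_{ba}(v)\doteq(A_b^{-v}V_{ab}^*A_a^{v})\otimes\Phi_{ba}(v).
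\]
A nonzero coefficient of the first factor is bounded below in the strip, so $\Phi_{ba}(v)$ is uniformly bounded there. Comparing with \eqref{eq:shift} at $v=1$ gives $\Phi_{ba}(1)=\gamma_{ba}V_{ab}^*$ for some scalar, that is, $A_bV_{ba}=\gamma_{ba}V_{ab}^*A_a$. Taking Hilbert--Schmidt norms,
\[
\omega(p_0=b,\,p_1=a)=|\gamma_{ba}|^2\,\omega(p_0=a,\,p_1=b).
\]
The two probabilities are nonzero, and they are equal by the invariances of $\omega$. So $|\gamma_{ba}|=1$, and \eqref{eq:TPhi} follows. Finally $\|\Phi_{ba}(v)\|=1$ on both boundary lines, so $\|\Phi_{ba}(v)\|\le1$ inside.
\end{proof}

The $\Phi_{ba}(v)$ are strongly continuous in the strip, as one sees on eigenvectors of $A$. Identities between their products therefore extend from imaginary arguments to the whole strip. For imaginary $v$, they satisfy the same relations as the $V_{ba}$ in Proposition~\ref{prop:flow}(a).

\begin{prop}\label{prop:ZF}
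For $v,w$ in the strip with $\re(v-w)>-1$,
\begin{equation}\label{eq:ZF}
\Phi_{ba}(v)\Phi_{ac}(w)=\sum_dR^{bc}_{da}(v-w)\,\Phi_{bd}(w)\Phi_{dc}(v).
\end{equation}
After multiplying all $V_{ba}$ by a common phase, we also have
\begin{equation}\label{eq:red}
A_bV_{ba}=V_{ab}^*A_a,\qquad \sum_b\Phi_{ab}(v)A_b\Phi_{ba}(v)=A_a .
\end{equation}
\end{prop}

\begin{proof}
We first show that \eqref{eq:ZF} holds with some weights $\tilde R$, and then that $\tilde R=R$.

Fix a face between positions $0$ and $1$, with bottom $(a,c)$ and top $(b,d)$. By \eqref{eq:TPhi}, the corresponding component of $T(v)$, seen as a map from $\cH_a\otimes\cH_c$ to $\cH_b\otimes\cH_d$, is
\[
\doteq\Phi_{ba}(1-v)\otimes V_{bd}^*\Phi_{ba}(v)V_{ac}.
\]
Since $T(v)$ commutes with the shift, \eqref{eq:TPhi} also holds at position $1$. The same component is thus a tensor product with second factor $\Phi_{dc}(v)$. Hence
\[
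V_{bd}^*\Phi_{ba}(v)V_{ac}=\tilde R^{bc}_{da}(v)\,\Phi_{dc}(v)
\]
for a scalar function $\tilde R$, continuous in the strip and holomorphic inside.

On the cylinder, this component is $R^{bc}_{da}(v)$ times a block of a row. By Lemma~\ref{lem:row} its norm is at most $|R^{bc}_{da}(v)|$, and this bound passes to the limit:
\[
|\tilde R^{bc}_{da}(v)|\,\|\Phi_{ba}(1-v)\|\,\|\Phi_{dc}(v)\|\le|R^{bc}_{da}(v)| .
\]
The two norms are bounded below in the strip and equal to $1$ on its boundary. The weights $R$ do not vanish in the open strip. So $\varrho=\tilde R/R$ is bounded and holomorphic, and $|\varrho|\le1$ by the maximum principle.

Now fix a row of $n$ faces, with bottom $p$ and top $q$. On the cylinder, the corresponding component of $T_L(v)$ is $R_v(q,p)$ times an operator that depends only on $n$ and the four corners. This remains true for $T(v)$. On the other hand, that component is
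\[
\tilde R_v(q,p)\,\Phi_{q_0p_0}(1-v)\otimes\Phi_{q_np_n}(v),
\]
up to a phase depending only on $(q_0,p_0)$. Therefore the product of $\varrho$ along a row depends only on $n$ and the corners.

Call a face \emph{diagonal} if $d=a$. It leads from the vertical edge $(b,a)$ to the vertical edge $(a,c)$, so any two vertical edges are joined by a row of diagonal faces of bounded length. Given a face and admissible corners, there is thus for large $n$ a row containing that face at least $n/C$ times. Decomposing $T(v)$ according to the corners and using Lemma~\ref{lem:row}, we get $\|T(v)\|\le C|\varrho(v)|^{n/C}$, where $\varrho$ is the ratio for that face. Since $T(v)\Omega=\Omega$, we must have $|\varrho|=1$ in the open strip. So $\varrho$ is constant.

For a diagonal face, $\tilde R(0)=R(0)=1$, so $\varrho=1$. Any other face can be completed by diagonal faces into a row having the same length and corners as a purely diagonal row. So $\varrho=1$ for all faces. This is \eqref{eq:ZF} for $w=0$. Conjugating by $A^w$ for imaginary $w$ and continuing analytically gives the general case.

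At $v=1$, $w=0$ and $c=b$, \eqref{eq:ZF} reads $\gamma_{ba}=\sum_d\gamma_{db}V_{bd}V_{bd}^*$. So all $\gamma_{ba}$ are equal, and a common phase makes them $1$. Then $\sum_bV_{ab}A_bV_{ba}=\sum_bV_{ab}V_{ab}^*A_a=A_a$, and conjugation by $A^v$ gives the last identity.
\end{proof}

\subsection{Spectrum of the corner transfer matrix}

Let $\mathcal P_a$ be the set of paths $p=(p_0,p_1,\dots)$ with $p_0=a$ and $p_j\in\{m,m+1\}$ for large $j$. Set
\[
E(p)=\tfrac12\sum_{j\ge1}j\,|p_{j+1}-p_{j-1}| .
\]

\begin{thm}\label{thm:spectrum}
There are constants $\lambda^\pm>0$ such that the eigenvalues of $A_a$, with multiplicity, are
\[
\lambda^\pm\sqrt{s_a}\;x^{E(p)},\qquad p\in\mathcal P_a,
\]
where $\pm1=(-1)^a$.
\end{thm}

\begin{proof}
\emph{Step 1: quantization.} Put $\hat A_a=s_a^{-1/2}A_a$ and $\hat\Phi_{ba}(v)=\hat A^vV_{ba}\hat A^{-v}$. By \eqref{eq:B} and \eqref{eq:ZF},
\begin{equation}\label{eq:ZFB}
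\hat\Phi_{ba}(v)V_{ac}=\sum_dB^{bc}_{da}(\zeta)\,V_{bd}\hat\Phi_{dc}(v).
\end{equation}
Since $T(i\tau)=T(0)$, \eqref{eq:TPhi} gives $\hat\Phi_{ba}(i\tau)=\nu_{ba}V_{ba}$ for some phases $\nu_{ba}$. As $B(1)$ is the identity, \eqref{eq:ZFB} gives $\nu_{ba}=\nu_{ac}$, so all these phases are equal. Then $\hat A^{i\tau}$ commutes with all $V_pV_q^*$ with $p,q$ of equal length, and is a scalar on each of $\cH^\pm$.

Let $\lambda^\pm$ be the largest eigenvalue of $\hat A$ on $\cH^\pm$. We have shown that $\hat A=\lambda^\pm x^{\mathsf H}$, where $\mathsf H$ has nonnegative integer eigenvalues, which we call \emph{levels}. The ordered eigenvalues of $\hat A_a$ are positive and continuous in $x\in(0,x_1]$. Hence the multiplicity of each level in $\cH_a$ does not depend on $x$. We compute it by letting $x\to0$, and $o(1)$ refers to this limit for the rest of the proof.

\emph{Step 2: each path gives an eigenvector.} By Proposition~\ref{prop:flow}(c), $\lambda^\pm\to1$, and level $0$ is spanned by two unit vectors $\psi_m\in\cH_m$ and $\psi_{m+1}\in\cH_{m+1}$. From \eqref{eq:red} we get
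\begin{equation}\label{eq:stat}
\sum_bV_{ba}^*A_b^2V_{ba}=A_a^2 .
\end{equation}
So if $\{a,b\}=\{m,m+1\}$, then $V_{ba}\psi_a$ equals $\psi_b+o(1)$ up to a phase. For $v\in[0,i\tau]$ it follows that $\hat\Phi_{ba}(v)\psi_a=V_{ba}\psi_a+o(1)$.

For $p\in\mathcal P_a$ let $\psi_p=V_{(p_0,\dots,p_n)}\psi_{p_n}$, with $n$ large and fixed. Up to a phase and $o(1)$, this vector does not depend on $n$. Finitely many distinct paths give orthonormal vectors. By \eqref{eq:ZFB} and \eqref{eq:x0},
\[
\hat\Phi_{ba}(v)V_{ac}=\zeta^{|b-c|/2}\,V_{ba}\hat\Phi_{ac}(v)+o(1).
\]
Let $p'=(p_1,p_2,\dots)$. Moving $\hat\Phi$ to the right through all the $V$'s gives
\[
\hat\Phi_{p_0p_1}(v)\psi_{p'}=\zeta^{\frac12\sum_j|p_{j+1}-p_{j-1}|}\psi_p+o(1)=\zeta^{E(p)-E(p')}\psi_p+o(1).
\]
Since $\hat A^v\psi_p=\hat\Phi_{p_0p_1}(v)\hat A^v\psi_{p'}$, induction yields $\zeta^{\mathsf H}\psi_p=\zeta^{E(p)}\psi_p+o(1)$, uniformly on $|\zeta|=1$. Taking a Fourier coefficient, $\psi_p$ is within $o(1)$ of the eigenspace of level $E(p)$.

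\emph{Step 3: there are no other eigenvectors.} Let $\psi\in\cH_a$ be a unit vector of level $k\ge1$. Apply $T_{ba}(\frac12)$ to $\psi\otimes\psi$. By \eqref{eq:TPhi} and Lemma~\ref{lem:T},
\[
\|\Phi_{ba}(\tfrac12)\psi\|^2\le|\la\Omega,\psi\otimes\psi\ra|+x^\alpha\le\|A\psi\|+x^\alpha=o(1).
\]
Now $V_{ab}^*\psi=A^{1/2}\Phi_{ba}(\frac12)A^{-1/2}\psi$. So the component of $V_{ab}^*\psi$ on levels $\ge k$ is $o(1)$. Since $\psi=\sum_bV_{ab}V_{ab}^*\psi$, induction on $k$ shows that $\psi$ is within $o(1)$ of the span of a fixed finite family of vectors $\psi_p$, uniformly in $\psi$. By Step 2, only the paths with $E(p)=k$ contribute. The multiplicity of level $k$ in $\cH_a$ is therefore the number of $p\in\mathcal P_a$ with $E(p)=k$.
\end{proof}

\section{Gibbs measures on isoradial graphs}\label{sec:gibbs}

For lists $\mathbf v,\mathbf w\in(0,1)^n$ and paths $p,q$ with the same endpoints, let $D(\mathbf v,\mathbf w)_{p,q}$ be the trace in \eqref{eq:local}. The parity of $p_0$ is fixed throughout.

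\subsection{Positivity}

\begin{lem}\label{lem:pos1}
For every matrix unit $X$, $\omega(X)\ge0$.
\end{lem}

\begin{proof}
Write $T=T_L(\frac12)$. For large $L$ we have $0\le T^rXT^r\le C_XT^{2r}$ entrywise. Indeed, a term of $T^rXT^r$ is a height function that is two-valued along a slit. Take the box of height $2r$ that extends $r$ columns beyond each end of the slit. Two points of its boundary at distance less than $r$ are joined by a geodesic along the boundary. The extension property thus allows us to refill the box without a slit, which changes the weight by a bounded factor and is boundedly many-to-one.

Let $|\Psi_L|$ be the vector of absolute values of the coordinates of $\Psi_L$, and $z_{qp}=\overline{\Psi_L(q)}\Psi_L(p)$. By Proposition~\ref{prop:gap}(a),
\[
\la\Psi_L,T^{2r}\Psi_L\ra\to2,\qquad \la|\Psi_L|,T^{2r}|\Psi_L|\ra\le2+o(1).
\]
So $\sum T^{2r}_{qp}(|z_{qp}|-\re z_{qp})\to0$. Since $\bigl||z|-z\bigr|^2=2|z|(|z|-\re z)$, the Cauchy--Schwarz inequality gives $\sum T^{2r}_{qp}\bigl||z_{qp}|-z_{qp}\bigr|\to0$. Therefore
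\[
\omega(X)=\lim\la\Psi_L,T^rXT^r\Psi_L\ra=\lim\la|\Psi_L|,T^rXT^r|\Psi_L|\ra\ge0.\qedhere
\]
\end{proof}

\begin{lem}\label{lem:pos2}
All coefficients of $D(\mathbf v,\mathbf w)$ are nonnegative.
\end{lem}

\begin{proof}
Iterating \eqref{eq:ZF} gives $\Phi_{ba}(v)=\sum R_v(q,p)V_q\Phi_{q_\ell p_\ell}(v)V_p^*$, where the sum is over paths of length $\ell$ with $q_0=b$ and $p_0=a$. For even $\ell$, define the truncation
\[
\Phi^\ell_{ba}(v)=\sum R_v(q,p)\,V_qV_{q_\ell p_\ell}V_p^* .
\]
By Lemma~\ref{lem:row} it is bounded uniformly in $\ell$ and in the strip.

Let $\re v=0$. Then $\Phi^\ell_{ba}(v)=U_\ell\Phi_{ba}(v)$, where $U=\sum_{d,c}V_{dc}\Phi_{dc}(v)^*$ and $U_\ell=\sum_qV_qUV_q^*$. The contraction $U_\ell$ commutes with $V_pV_{p'}^*$ for all $p,p'$ of equal length at most $\ell$. Its weak limit points are thus scalars on each of $\cH^\pm$. By \eqref{eq:stat}, the trace of $A^2U_\ell$ on $\cH^\pm$ does not depend on the even number $\ell$. On the parity class of $b$, $U_\ell$ therefore converges weakly to
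\[
f(v)=\sum_{d\equiv b}\sum_c\Tr\bigl(A_d^{2-v}V_{dc}A_c^vV_{dc}^*\bigr).
\]
This function is bounded and holomorphic in the strip, and positive for $v\in(0,1)$. The coefficients of $\Phi^\ell_{ba}(v)-f(v)\Phi_{ba}(v)$ are uniformly bounded and tend to $0$ on $\re v=0$. By subharmonicity of their logarithms, they tend to $0$ in the open strip.

For $v\in(0,1)$, $\Phi_{ba}(v)$ is thus a bounded weak limit of nonnegative combinations of operators $V_qV_p^*$ with lengths $|q|=|p|+1$. We take these limits one factor at a time in the trace. It remains to treat $\Tr(AV_qV_p^*AV_{q'}V_{p'}^*)$ with $|q|-|p|=|q'|-|p'|=n$. By \eqref{eq:red}, $AV_q=V_{\bar q}^*A$, where $\bar q$ is the reversed path. So this trace equals
\[
\Tr\bigl(A^2\,V_{\bar p}V_{q'}\,(V_{\bar q}V_{p'})^*\bigr).
\]
The two products have equal length. This is either $0$ or the value of $\omega$ on a matrix unit, and Lemma~\ref{lem:pos1} applies.
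\end{proof}

\subsection{Locality: proof of Theorem~\ref{thm:local}}

Consider a lens with $n$ train-tracks. Each ordering $\sigma$ of the tracks gives a list of parameters $\mathbf v$, and we write $D_\sigma=D(\mathbf v,\mathbf v)$. To the exchange of the tracks in positions $i$ and $i+1$ we associate the matrix $R_i(v_{i+1}-v_i)$. By the Yang--Baxter and inversion relations, the product $\mathbf R_{\sigma'\sigma}$ along a sequence of exchanges leading from $\sigma$ to $\sigma'$ depends only on $\sigma$ and $\sigma'$. If $\sigma'$ has parameters $\mathbf w$, then \eqref{eq:ZF} gives
\begin{equation}\label{eq:cov}
D_\sigma=D(\mathbf v,\mathbf w)\,\mathbf R_{\sigma'\sigma}=\mathbf R_{\sigma'\sigma}^{-1}D_{\sigma'}\mathbf R_{\sigma'\sigma}.
\end{equation}
Moreover, by \eqref{eq:red}, if $X$ acts only on the first $n-1$ steps, then the last track can be deleted in $\Tr(D_\sigma X)$. The same holds for the first track. In particular $\Tr D_\sigma=1$.

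\emph{The formula defines a probability measure.} Let $\sigma,\sigma'$ be the orderings along the left and right boundaries. Sweeping the lens shows that the coefficients of $\mathbf R_{\sigma'\sigma}$ are its normalized partition functions. The total mass of \eqref{eq:local} is then $\Tr(D(\mathbf v,\mathbf w)\mathbf R_{\sigma'\sigma})=\Tr D_\sigma=1$, and Lemma~\ref{lem:pos2} gives positivity. The trace in \eqref{eq:local} involves only boundary heights, so the Gibbs property holds inside the lens.

\emph{The measure is local.} For a vertex $y$, let $I(y)$ be the set of tracks passing below $y$. Given a height $a_y$, put
\[
\Pi_y=\mathbf R_{\sigma''\sigma}^{-1}\,\mathbf 1\{p_{|I(y)|}=a_y\}\,\mathbf R_{\sigma''\sigma},
\]
where $\sigma''$ is any ordering that lists $I(y)$ first. This does not depend on $\sigma''$, because $R_i$ changes only $p_i$. For a set of vertices $S$, the sweep and \eqref{eq:cov} give
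\begin{equation}\label{eq:joint}
\PP(h_y=a_y\text{ for all }y\in S)=\Tr\Bigl(D_\sigma\prod_{y\in S}\Pi_y\Bigr),
\end{equation}
where the factors are ordered from right to left as the sweep meets them.

If $I(y)\subset I(y')$, one ordering serves for both vertices, so $\Pi_y$ and $\Pi_{y'}$ commute. If neither set contains the other, take a track in $I(y)\setminus I(y')$ and a track in $I(y')\setminus I(y)$. They cross, and the sweep meets $y$ first exactly when the first track has the smaller parameter. The product is therefore determined by the sets $I(y)$.

By \eqref{eq:cov}, the ordering $\sigma$ in \eqref{eq:joint} can be replaced by any other one. List first the tracks below all of $S$, and last those above all of $S$. The $\Pi_y$ then act only on the remaining steps, so these tracks can be deleted. Hence \eqref{eq:joint} depends only on the tracks separating $S$, on their parameters, and on the side of each on which each $y$ lies.

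This information is determined by the steps of paths joining the vertices of $S$. Indeed, tracks with the same parameter do not cross, so they are ordered from bottom to top. The number of them below $y'$, minus the number below $y$, is the net number of steps in the corresponding direction along any path from $y$ to $y'$.

\emph{Infinite volume.} Exhaust $\G^\diamond$ by finite simply connected unions of rhombi, and complete each of them into a convex polygon. By locality, the laws obtained from these polygons are consistent. They define a Gibbs measure $\PP_m$ which, by locality again, satisfies \eqref{eq:local} on every lens of $\G^\diamond$. \qed

\subsection{Local height probabilities: proof of Theorem~\ref{thm:lhp}}

A single vertex is separated by no track, so $\PP_m(h_y=a)=\Tr A_a^2$. By Theorem~\ref{thm:spectrum}, this is proportional to $s_a\sum_{p\in\mathcal P_a}x^{2E(p)}$ on each parity class. This one-dimensional sum is evaluated in \cite[Section 2]{ABF}: for $0<z<1$,
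\begin{equation}\label{eq:sum}
\sum_{p\in\mathcal P_a}z^{E(p)/2}=\frac{z^{(a-m)(a-m-1)/4}}{\prod_{n\ge1}(1-z^n)}
\sum_{n\in\Z}\Bigl(z^{r(r-1)n^2+(rm-(r-1)a)n}-z^{(rn+a)((r-1)n+m)}\Bigr).
\end{equation}
Take $z=x^4$ and set $G(a)=x^{(rm-(r-1)a)^2/(r(r-1))}$. By \eqref{eq:theta}, $s_ax^{(a-m)(a-m-1)}$ is proportional to $\vt(a)G(a)$. Hence $\PP_m(h_y=a)$ is proportional to
\begin{equation}\label{eq:images}
\vt(a)\sum_{n\in\Z}\bigl(G(a+2rn)-G(-a+2rn)\bigr).
\end{equation}
By Poisson summation, the last sum is proportional to $\chi_m(a)$. \qed

\subsection{Pure phases}

\begin{prop}\label{prop:pure}
On every isoradial graph, the $2(r-2)$ measures of Theorem~\ref{thm:local} are distinct. If all rhombi are translates of each other, these measures are ergodic under parity-preserving translations. In that case every limit as $L\to\infty$ of the law of a row on the infinite cylinder is a mixture of their row laws.
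\end{prop}

\begin{proof}
Up to a factor, $\chi_m(a)$ is the Dirichlet heat kernel of $[0,1]$ between $m/(r-1)$ and $a/r$. This kernel is strictly totally positive \cite{Kar}, so $\chi_m(3)/\chi_m(1)$ is strictly increasing in $m$. The measures are therefore distinct.

Identify $e'_k\otimes e_i$ with $|e_i\ra\la e_k|$, so that $\Omega$ becomes $A$. By Proposition~\ref{prop:vo}, $T_{ba}(v)$ acts as $\xi\mapsto\Phi_{ba}(v)\,\xi\,A^vJ_{ab}A^{-v}$ for some operator $J_{ab}$. The equation $T(0)\Omega=\Omega$ and \eqref{eq:red} force $J_{ab}=V_{ab}$. Thus $T_{ba}(v)\xi=\Phi_{ba}(v)\,\xi\,\Phi_{ab}(v)$.

Take two events in two lenses joined by an upward path with parameters $v_1,\dots,v_n$. By \eqref{eq:local}, their joint probability is $\la\xi',T(v_n)\cdots T(v_1)\xi\ra$, where $\la\Omega,\xi\ra$ and $\la\xi',\Omega\ra$ are their individual probabilities. By Lemma~\ref{lem:T} and the three lines theorem, $T(v)$ has norm less than $1$ on $\{\Omega^\pm\}^\perp$ for all $v\in(0,1)$. This gives exponential mixing in the direction of the upward diagonal, hence ergodicity.

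Along a straight line all parameters equal some $v$. The trace in \eqref{eq:local} is constant for imaginary $v$, hence in the strip. At $v=0$ it equals $\omega(|p\ra\la p|)$. The law of a row on the cylinder is the square of the Perron--Frobenius vector, which lies in $\cG_L$ by Proposition~\ref{prop:gap}. Proposition~\ref{prop:flow} gives the last claim.
\end{proof}

\section{Free energy and phase transition}\label{sec:phase}

\subsection{Free energy: proof of Theorem~\ref{thm:free}}

We use Kenyon's deformation argument \cite{Ken}, as is done in \cite{BTR}. Let $\mathsf p$ be the pressure, that is minus the free energy, for the normalized weights $R$. By the extension property it does not depend on boundary conditions. We must show that $\mathsf p=0$.

Consider a smooth periodic deformation $v_e(s)$ of the angles. Let $\EE_s$ be the average of the two measures $\PP_1$ of opposite parities at time $s$. It is a Gibbs measure, and it is periodic by locality. Jensen's inequality in a large box gives
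\begin{equation}\label{eq:jensen}
\mathsf p(s')\ge\mathsf p(s)+\sum_{e\in\mathsf E_1}\EE_s\bigl[\log R(v_e(s'))-\log R(v_e(s))\bigr].
\end{equation}
By locality, $\EE_s[\partial_v\log R(v_e)]$ depends only on the rhombus of $e$. We may thus compute it in the tiling by translates of that rhombus. For such tilings $\mathsf p=0$ at every angle, by Proposition~\ref{prop:gap}(a). So \eqref{eq:jensen} shows that this expectation vanishes. For a general graph, $\mathsf p(s)$ is locally Lipschitz, and \eqref{eq:jensen} now shows that its derivative vanishes wherever it exists. Hence $\mathsf p$ is constant along the deformation.

Deform each edge direction $\theta$ into $\arg(\cos\theta+is\sin\theta)$, for $0<s\le1$. This preserves the cyclic order of directions and gives periodic rhombus tilings. As $s\to0$, the two corners of a rhombus that contain a vertical direction open up to $\pi$. Its weight tends to the indicator that the heights at these two corners agree. The diagonals joining such corners point upwards and form disjoint paths covering all vertices, $O(n)$ of them in a box of size $n$. Summing along these paths gives $\limsup_{s\to0}\mathsf p(s)\le0$. An alternating configuration gives $\liminf_{s\to0}\mathsf p(s)\ge0$. So $\mathsf p=0$, which is the local formula.

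For the singularity, Poisson summation in \eqref{eq:kappa} gives
\[
\log\kappa(v)=\sum_{k\in\Z}\int_{\mathbb R}K_v(u)\,e^{2\pi iku/\eps}\,du .
\]
The terms $k$ and $-k$ are equal. For $k\ge1$ we close the contour in the upper half-plane. A simple pole at $u=i\pi j/r$ contributes a multiple of $t^{jk}$, and the resulting series converges for $|t|<1$.

If $r$ is odd, the zeros of $\cosh u$ are cancelled by those of $\cosh((r-2)u)$, and all poles are of this kind. If $r$ is even, the poles at odd multiples of $i\pi/2$ are double. Near the first one,
\[
K_v(u)\sim-\frac{\sin\pi v}{\pi r}\,(u-i\pi/2)^{-2}.
\]
Since $2\pi/\eps=(r/\pi)\log(1/t)$, the terms $k=\pm1$ contribute $\frac4\pi\sin(\pi v)\,t^{r/2}\log(1/t)$. The other logarithmic terms are $O(t^r\log t)$. \qed

\subsection{Critical exponents: proof of Corollary~\ref{cor:exp}}

We first check that the denominator in Theorem~\ref{thm:lhp} is the same for both parities. Since $\vt$ is odd and $2r$-periodic, \eqref{eq:images} shows that $\sum_{a=1}^{r-1}(-1)^a\vt(a)\chi_m(a)$ is proportional to $\sum_{a\in\Z}(-1)^a\vt(a)G(a)$. By \eqref{eq:theta}, the latter is a combination of the sums
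\[
\sum_{a\in\Z}(-1)^ax^{a^2+(2n-2m-1)a},\qquad n\in\Z .
\]
Each of them vanishes, by the substitution $a\mapsto2m+1-2n-a$. Therefore
\[
\tfrac12\,\EE_m\bigl[o_j(h_y)+o_j(h_{y'})\bigr]
=\frac{\sum_{a=1}^{r-1}\sin(\pi ja/r)\,\chi_m(a)}{\sum_{a=1}^{r-1}\vt(a)\,\chi_m(a)} .
\]
By orthogonality of sines, the numerator equals
\[
\frac r2\sum_{k\in j+2r\Z}t^{\frac{k^2}{8(r-1)}}\sin\frac{\pi km}{r-1},
\]
in which $k=j$ has the smallest exponent. The denominator is $\frac r2\,t^{\frac1{8(r-1)}}\bigl(\sin\frac{\pi m}{r-1}+o(1)\bigr)$. \qed

\appendix
\section{Proof of Proposition~\ref{prop:flow}}\label{app}

\paragraph{A spin chain.} Give each edge $[j,j+1]$ a spin space with basis the pairs $(a,b)$, $|a-b|=1$. Call a vertex \emph{matched} if its two edges assign it the same height. Paths are the configurations in which all vertices are matched. Let $\mathsf h_j$ be $\partial_\zeta B_j(1)$ if $j$ is matched, and a large constant otherwise. This nearest-neighbor interaction is smooth in $x\in[0,x_1]$, is invariant under translations and the reflection, and preserves the set of matched vertices.

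Unmatched vertices cut the ring into segments. Each segment has energy at least $-C$, since any of its states can be completed, by a bounded number of fixed heights, into a state of a ring to which Proposition~\ref{prop:gap}(c) applies. If the constant is large enough, $\cG_L$ is therefore a spectral subspace of $H=\sum_j\mathsf h_j$, separated from the rest of the spectrum by a gap at least $\alpha/2$, for all $x\in[0,x_1]$ and large $L$.

\paragraph{The spectral flow.} By \cite[Section 2]{BMNS} there is then a function $\mathsf w$, depending only on the gap and decaying faster than any power, such that the unitary flow $Z_{L,x}$ generated by
\[
\sum_j\int_{\mathbb R}\mathsf w(s)\,e^{isH}(\partial_x\mathsf h_j)\,e^{-isH}\,ds
\]
maps $\cG_L$ at $0$ onto $\cG_L$ at $x$. It commutes with translations, with the reflection, and with the projections on paths of either parity. Let $\Psi_L^{m,\pm}$ be the images of the alternating paths.

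Restrict $H$ in the $j$-th integral to the $n$-neighborhood of $j$ and take differences in $n$. By the Lieb--Robinson bound, that integral equals $\sum_{n<L/2}\mathsf d_{j,n}(x)+O(L^{-\infty})$. Here $\mathsf d_{j,n}$ is supported within distance $n$ of $j$, independent of $L$, continuous in $x$, and of norm $O(n^{-\infty})$. Such an interaction satisfies a Lieb--Robinson bound and generates automorphisms $\varphi_x$ of the infinite chain \cite{BMNS,NSY}. For local $X$, both $\varphi_x(X)$ and $Z_{L,x}^*XZ_{L,x}$, for large $L$, are approximated in norm by the same local operators.

Distinct alternating paths differ on every edge, so the off-diagonal coefficients of $X$ in our basis tend to $0$. The diagonal ones tend to $\omega^\pm(X)=\omega_0^\pm(\varphi_x(X))$, where $\omega_0^\pm$ are the alternating product states.

\paragraph{Cutting at the origin.} The terms $\mathsf d_{j,n}$ that straddle the vertex $0$ have a norm-convergent sum. Removing them gives mirror automorphisms $\varphi_x^{\mathrm L},\varphi_x^{\mathrm R}$ of the two half-chains. By the interaction picture,
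\[
\varphi_x(X)=u_x^*\,(\varphi_x^{\mathrm L}\otimes\varphi_x^{\mathrm R})(X)\,u_x
\]
for a norm-continuous family of unitaries $u_x$.

Let $\pi_0^\pm$ be the irreducible representation of the right half-chain, on a space $\mathcal K^\pm$, defined by the product state $\omega_0^\pm$. Set $\pi^\pm=\pi^\pm_0\circ\varphi_x^{\mathrm R}$, and use the mirror representation for the left half. Then $\omega^\pm$ is given by a vector $\Omega^\pm\in\mathcal K^\pm\otimes\mathcal K^\pm$, the image of a product vector under $u_x$. This vector is norm-continuous in $x$, and so are the projections $\pi^\pm(\mathbf 1\{p_0=a\})$. This proves (c).

Splitting off the first edge, write $\mathcal K^\mp$ as the spin space tensored with an irreducible representation of the remaining edges. The shift exchanges $\omega^+$ and $\omega^-$. This representation and $\pi^\pm$ thus have a normal state in common, so they are equivalent. The equivalence gives isometries $\mathcal K^\pm\to\mathcal K^\mp$ that prepend a given edge.

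Let $\cH_a\subset\mathcal K^\pm$, where $\pm1=(-1)^a$, be the subspace in which the first height is $a$ and all vertices are matched. Let $V_{ba}$ prepend the edge $(b,a)$. The relations in (a) are immediate, and $\Omega^\pm\in\cF^\pm$ because $\omega^\pm$ is supported on paths of the right parity. Finally, the compression to $\cH^\pm$ of a matrix unit on the first $n$ edges is either $0$ or some $V_pV_q^*$. Irreducibility on $\cH^\pm$ therefore follows from that of $\pi^\pm$. The same argument applies to $\cF^\pm$. \qed

\end{document}
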